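\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ric}{Ric}
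\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Normal subgroups of type $\FP_n$]{Normal subgroups of type $\FP_n$ in complex hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a normal subgroup of type $\FP_n$ in a cocompact lattice of $\PU(n,1)$ is trivial or has finite index. Nothing is assumed about the quotient, and $n$ cannot be lowered to $n-1$. More generally, for a class of aspherical projective $n$--folds, we show that every normal subgroup of type $\FP_n$ in the fundamental group comes from a holomorphic Seifert fibration.
\end{abstract}

\maketitle

\section{Introduction}

A group $G$ is of \emph{type $\FP_k$} if the trivial $\QQ[G]$--module $\QQ$ has a projective resolution that is finitely generated in degrees at most $k$. (We always use rational coefficients for this notion. It is implied by the integral version, and hence by type $\mathrm{F}_k$, the existence of a classifying space with finite $k$--skeleton.) Type $\FP_1$ is finite generation, and finitely presented groups are of type $\FP_2$.

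By a theorem of Margulis, a normal subgroup of an irreducible lattice of higher rank is finite or has finite index~\cite{Margulis}. Cocompact lattices of rank one are hyperbolic groups and have many normal subgroups, so the question there is which finiteness properties these subgroups can have. A nontrivial normal subgroup of infinite index in a closed hyperbolic surface group is never finitely generated. On the other hand, the fiber group of a fibered hyperbolic $3$--manifold has every finiteness property.

The aim of this paper is to answer the question for cocompact lattices in $\PU(n,1)$. Llosa Isenrich--Py showed that arithmetic lattices of the simplest type have finite index subgroups that map onto $\ZZ$ with kernel of type $\mathrm{F}_{n-1}$ but not $\mathrm{F}_n$~\cite{LP}. The published obstructions to doing better that we know of all restrict the quotient. The non-vanishing of the $n$th $L^2$--Betti number rules out kernels of type $\FP_n$ for maps onto $\ZZ$. Kapovich ruled out finitely presented kernels when $n=2$ and the quotient is a surface group~\cite{Kapovich}; see also the survey~\cite{KapovichSurvey}. We show that no quotient does better than $\ZZ$.

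\begin{theorem}\label{th:lattice}
Let $\Gamma$ be a cocompact lattice in $\PU(n,1)$. Every normal subgroup of $\Gamma$ of type $\FP_n$ is trivial or has finite index.
\end{theorem}

By~\cite{LP}, the theorem is false with $\FP_{n-1}$ in place of $\FP_n$ for every $n\geq2$. We deduce it from a description of the normal subgroups of type $\FP_n$ in a larger class of groups.

\begin{theorem}\label{th:fibration}
Let $M$ be an aspherical projective manifold of complex dimension $n$ with residually finite fundamental group $\Gamma$. Suppose that $M$ carries a polarized complex variation of Hodge structure whose Griffiths line bundle is ample. If $N$ is a nontrivial normal subgroup of $\Gamma$ of infinite index and of type $\FP_n$, then there is a holomorphic Seifert fibration $f\colon M\to Y$ with $0<\dim Y<n$ such that $N$ is commensurable with the image in $\Gamma$ of the fundamental group of a general fiber. Moreover, $N$ is of type $\FP_\infty$.
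\end{theorem}

In Theorem~\ref{th:fibration}, a \emph{holomorphic Seifert fibration} is the projection to the leaf space of a nonsingular holomorphic foliation whose leaves are all compact with finite holonomy. Thus $Y$ is a compact complex orbifold and $f$ is a submersion in orbifold charts. The Griffiths line bundle is recalled in Section~\ref{subsec:vhs}. It is ample whenever the period map is an immersion, as it is for the adjoint variation on a ball quotient.

We mention some related results. A surjection from a K\"ahler group onto a hyperbolic surface group with finitely generated kernel is induced by a holomorphic map to a curve; this goes back to Siu and Beauville, see~\cite{Catanese}. For an aspherical complex surface and a finitely presented kernel, Kapovich showed that this map is a nonsingular fibration~\cite{Kapovich}. Hillman~\cite{Hillman} and Kotschick~\cite{Kotschick} proved similar statements for surface bundles. In these results the holomorphic map comes from the geometry of the quotient group. In Theorem~\ref{th:fibration} the quotient is arbitrary, and at the outset it is not known to have any nontrivial linear representation. On the holomorphic side, Liu~\cite{Liu} and Koziarz--Mok~\cite{KM} showed that a compact ball quotient has no holomorphic submersion onto a ball quotient of smaller positive dimension. Our last step adapts the argument of Koziarz--Mok.

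\subsection{Outline of the proof}

Let $Q=\Gamma/N$ and let $\hM\to M$ be the cover with deck group $Q$. The $L^2$--cohomology of $\Gamma$ lives in degree $n$. From this we show that $Q$ is residually finite and that the first nonzero $L^2$--Betti numbers of $Q$ and $N$ occur in positive degrees $a$ and $b$ with $a+b=n$.

For a local system $V$ on $M$, we study the monodromy of $Q$ on the finite dimensional space $H^b(N;V)$. Comparing dimensions in finite covers, we find that for suitable $V$ nearly all of the middle $L^2$--cohomology of $\hM$ is spanned by products
\[
\varepsilon\wedge\gamma.
\]
Here $\gamma$ is an $L^2$ harmonic $a$--form with values in a variation of Hodge structure $E$ assembled from this monodromy, and $\varepsilon$ is a $b$--form on $M$ with values in $\Hom(E,V)$. The middle cohomology contains a space of holomorphic $n$--forms. The dimension count is precise enough to show that the holomorphic products have no common zero.

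We then show that the period map of $E$ has generic rank $a$, that its generic leaves have compact closure, and that the factors $\gamma$ of the holomorphic products are holomorphic forms vanishing along these leaves. As the forms $\gamma$ have no common zero, the foliation has no singularities. This gives Theorem~\ref{th:fibration}. For a ball quotient, a Chern class identity and the Schwarz lemma exclude such a foliation.

\subsection{Organization of paper}

Section~\ref{sec:background} collects what we need about $L^2$--Betti numbers and Hodge theory. The degrees $a$ and $b$ are found in Section~\ref{sec:degrees}, the products in Section~\ref{sec:products} and the foliation in Section~\ref{sec:foliation}. Ball quotients are treated in Section~\ref{sec:ball}. The two theorems are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:remarks} discusses their hypotheses.

\section{\texorpdfstring{$L^2$}{L2}--Betti numbers and variations of Hodge structure}\label{sec:background}

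In this section we state the results that we quote and draw two consequences. Local systems and representations are complex and finite dimensional.

\subsection{Approximation}

We write $\beta_i(G)$ for the $i$th $L^2$--Betti number of a group $G$; see~\cite{Luck}. A \emph{residual chain} is a descending sequence of finite index normal subgroups with trivial intersection.

\begin{theorem}\label{th:approx}
Let $(G_s)$ be a residual chain in a finitely generated group $G$.
\begin{enumerate}
\item For a matrix over $\CC[G]$, the rank of its action on $\CC[G/G_s]$, divided by $[G:G_s]$, converges to its von Neumann rank.
\item If $G$ is of type $\FP_{i+1}$ and $W$ is a representation of $G$, then
\[
\lim_{s\to\infty}\frac{\dim H^i(G_s;W)}{[G:G_s]}=\beta_i(G)\dim W.
\]
\end{enumerate}
\end{theorem}

Item (1) is Jaikin-Zapirain's extension of L\"uck approximation~\cite[Theorem~1.3]{Jaikin}. Item (2) follows from (1) and the theorem of Boschheidgen--Jaikin-Zapirain that twisting a matrix by $W$ multiplies its von Neumann rank by $\dim W$~\cite[Theorem~1.1]{BJ}.

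\begin{theorem}[Sauer--Thom~\cite{ST}]\label{th:ST}
Let $H$ be a normal subgroup of infinite index in a countable group $G$. If $\beta_j(H)=0$ for $j<k$ and $\beta_k(H)<\infty$, then $\beta_k(G)=0$.
\end{theorem}

\subsection{Variations of Hodge structure}\label{subsec:vhs}

By a \emph{variation} we mean a polarized complex variation of Hodge structure. This is a flat bundle $(V,D)$ with a Hermitian metric $h$ and a smooth orthogonal splitting $V=\bigoplus V^k$ such that
\[
D=\partial+\dbar+\theta+\theta^*,
\]
where $\partial+\dbar$ is a metric connection preserving the splitting and $\theta$ is a $(1,0)$--form sending $V^k$ to $V^{k-1}$. The Hermitian form $\sum(-1)^kh|_{V^k}$ is flat, and we write $\{\alpha,\alpha'\}$ for the pairing it induces on $V$--valued forms. The subbundles $F^k=\bigoplus_{l\geq k}V^l$ are holomorphic. On a cover where $V$ is trivial they define the \emph{period map} to a flag variety, whose differential has kernel $\ker\theta$. The semipositive form
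\[
\omega_V=i\tr(\theta\wedge\theta^*)
\]
is the curvature of the \emph{Griffiths line bundle} $\bigotimes_k\det F^k$. Both $h$ and $\omega_V$ are pulled back by the period map.

A $(p,q)$--form with values in $V^k$ has \emph{level} $p+k$. We set $D'=\partial+\theta^*$ and $D''=\dbar+\theta$, so that $D''$ preserves levels. Deligne's K\"ahler identities~\cite[Section~2]{Zucker} have the following standard consequences on a complete K\"ahler manifold of dimension $n$ with K\"ahler form $\omega$.
\begin{itemize}
\item The operators $D$, $D'$ and $D''$ have the same $L^2$ harmonic forms. The space of these forms is graded by level and is preserved by contraction with $\omega$.
\item A $D$--closed $L^2$--form differs from its harmonic projection by an $L^2$--limit of forms $D\alpha$ with $\alpha$ compactly supported. The same holds for $D''$.
\end{itemize}
In addition, a primitive $j$--form $\alpha$ of pure level satisfies the pointwise Hodge--Riemann relation
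\begin{equation}\label{eq:HR}
\{\alpha,\alpha\}\wedge\omega^{n-j}=c\,\abs{\alpha}^2\omega^n,
\end{equation}
where $c\neq0$ depends only on $n$, $j$ and the level.

For local systems on $M$ we write $\Ext^j(U,V)=H^j(M;\Hom(U,V))$.

\begin{theorem}[{Simpson~\cite[Sections~1, 2 and~4]{Simpson}}]\label{th:simpson}
Let $M$ be a projective manifold.
\begin{enumerate}
\item The differential graded category of semisimple local systems on $M$, with the de Rham complexes of the systems $\Hom(U,V)$ as morphisms, is quasi-equivalent to the category with morphisms $\Ext^*(U,V)$ and zero differential.
\item Scaling the Higgs field by $\tau\in\CC^*$ defines a rank preserving autoequivalence $V\mapsto\tau V$ of the latter graded category. This is an action of $\CC^*$ on isomorphism classes, and it fixes every variation. Conversely, if $\tau V\cong V$ for some $\tau$ that is not a root of unity, then $V$ underlies a variation.
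\end{enumerate}
\end{theorem}

Item (1) comes from the multiplicative quasi-isomorphisms from $(\ker D',D'')$ to the de Rham complex and to its cohomology. In item (2), the map on morphisms multiplies Dolbeault forms of type $(p,q)$ by $\tau^p$.

\subsection{A potential with bounded gradient}

The idea that variations lead to K\"ahler hyperbolicity in Gromov's sense is due to Eyssidieux~\cite{Eyssidieux}. We use it in the following form.

\begin{lemma}\label{lem:potential}
Let $E$ be a variation on a compact complex manifold $X$ and let $X'\to X$ be a cover on which $E$ is trivial as a flat bundle. There are a smooth function $\varphi$ on $X'$ and a constant $C$ such that $d\varphi$ is bounded and $\omega_E\leq i\partial\dbar\varphi\leq C\omega_E$.
\end{lemma}

\begin{proof}
Let $e$ be a nonzero flat section of a variation and let $v$ be a tangent vector of type $(1,0)$. Write $\theta_v=A+iB$ with $A$ and $B$ Hermitian. From $\partial e=-\theta e$, $\dbar e=-\theta^*e$ and $\dbar\theta=0$ we get
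\begin{equation}\label{eq:levi}
\partial_v\log\abs{e}^2=-2\frac{\langle\theta_ve,e\rangle}{\abs{e}^2},\qquad
\partial_v\partial_{\bar v}\log\abs{e}^2=4\,\frac{\abs{(Ae)^\perp}^2+\abs{(Be)^\perp}^2}{\abs{e}^2},
\end{equation}
where $\perp$ denotes the component orthogonal to $e$.

Let $d=\rk E$ and fix a flat trivialization $\CC^d\to E$ on $X'$. Its $j$th exterior power $e_j$ is a flat section of the variation $\Hom(\Lambda^j\CC^d,\Lambda^jE)$. Set $\varphi=\sum_j\log\abs{e_j}^2$. The upper bounds follow from~\eqref{eq:levi}.

For the lower bound, take a singular value decomposition of the trivialization at a point, with singular values $\lambda_1\geq\dots\geq\lambda_d$ and orthonormal basis $u_1,\dots,u_d$ of $E$. Then $e_j=\sum_{\abs{I}=j}\lambda_I\,u_I\otimes u'_I$, and $J=\{1,\dots,j\}$ has $\lambda_J^2\geq2^{-d}\abs{e_j}^2$. Suppose $k\leq j<l$ and let $I$ be obtained from $J$ by replacing $k$ with $l$. The vector $u_I\otimes u'_J$ is orthogonal to $e_j$, and its coefficient in $Ae_j$ is $\pm\lambda_JA_{lk}$. The same holds for $B$. Hence $\partial_v\partial_{\bar v}\varphi$ is at least a positive constant times the squared norm of the off-diagonal part of $\theta_v$ in the basis $(u_k)$.

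The matrix $\theta_v$ is nilpotent. The nilpotent matrices of norm one form a compact set containing no diagonal matrix, so the off-diagonal part of $\theta_v$ has norm at least a positive constant times $\abs{\theta_v}$. A multiple of $\varphi$ now has the required properties.
\end{proof}

From here to the end of Section~\ref{sec:foliation}, $M$, $\Gamma$ and $N$ are as in Theorem~\ref{th:fibration}. We fix a residual chain $(\Gamma_r)$ in $\Gamma$ and let $R_r=\CC[\Gamma/\Gamma_r]$, a unitary local system on $M$.

Let $\mathbb{V}$ be the given variation. The top summand of $\bigotimes_k\Lambda^{\rk F^k}\mathbb{V}$ is the Griffiths line bundle. Taking a large tensor power, we obtain a variation $V_0$ whose top summand $L=V_0^w$ is an ample line bundle with the following property. For each $p\in M$, there is a metric on $L$ that is smooth off $p$, has local weight $2n\log\abs{z-p}$ up to a smooth function, and has curvature bounded below by a K\"ahler form. The $L^2$--estimates for $\dbar$~\cite[Chapter~VIII]{Demailly} then give:
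\begin{itemize}
\item[$(*)$] On any cover of $M$, any finitely supported set of values over $p$ is attained by an $L^2$ holomorphic section of $K_M\otimes L\otimes R$, for any unitary local system $R$.
\end{itemize}

\begin{lemma}\label{lem:singer}
The universal cover $\tM$ has a K\"ahler form that is the differential of a bounded form and whose metric is bi-Lipschitz to a $\Gamma$--invariant one. We have $\beta_i(\Gamma)=0$ for $i\neq n$ and $\beta_n(\Gamma)>0$.
\end{lemma}

\begin{proof}
By ampleness, $\omega_{\mathbb{V}}+i\partial\dbar\psi$ is K\"ahler for some function $\psi$ on $M$. With $\varphi$ from Lemma~\ref{lem:potential}, the form $i\partial\dbar(\varphi+\psi)$ is as required. Gromov proved that a complete K\"ahler manifold whose K\"ahler form has a bounded primitive has no nonzero $L^2$ harmonic forms outside the middle degree~\cite{Gromov}. Reduced $L^2$--cohomology is a bi-Lipschitz invariant, so $\beta_i(\Gamma)=0$ for $i\neq n$.

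Holomorphic $n$--forms with values in $L$ are harmonic $V_0$--valued forms. By Kodaira vanishing and Riemann--Roch, we get $\dim H^n(\Gamma_r;V_0)\geq[\Gamma:\Gamma_r]\dim H^0(M,K_M\otimes L)$. The last factor is positive by $(*)$, so $\beta_n(\Gamma)>0$ by Theorem~\ref{th:approx}.
\end{proof}

\section{The \texorpdfstring{$L^2$}{L2}--Betti numbers of the kernel and the quotient}\label{sec:degrees}

The purpose of this section is to locate the first nonzero $L^2$--Betti numbers of $N$ and of $Q=\Gamma/N$. Let $\pi\colon\Gamma\to Q$ be the projection and set $N_r=N\cap\Gamma_r$. Since $\Gamma$ and $N$ are of type $\FP_n$, so is $Q$.

The group $\Gamma$ is torsion-free, so $N$ is infinite and $\beta_0(N)=0$. Also $\beta_j(N)<\infty$ for $j\leq n$. By Theorem~\ref{th:ST} and Lemma~\ref{lem:singer}, some $\beta_j(N)$ with $j<n$ is nonzero. We define
\[
b=\min\{j\mid\beta_j(N)\neq0\}\quad\text{and}\quad a=n-b.
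\]
Both numbers lie between $1$ and $n-1$.

\begin{lemma}\label{lem:rf}
The group $Q$ is residually finite.
\end{lemma}

\begin{proof}
Suppose that $g\neq1$ lies in every finite index subgroup of $Q$. Let $N'=\pi^{-1}\langle g\rangle$, a group of type $\FP_n$. Then $\beta_b(N')<\beta_b(N)$. This follows from multiplicativity if $g$ has finite order and from Theorem~\ref{th:ST} otherwise.

Set $N'_r=N'\cap\Gamma_r$. As $g\in\pi(\Gamma_r)$, we have $N'_r/N_r\cong\langle g\rangle$ and $[N':N'_r]=[N:N_r]$. The group $\pi(\Gamma_r)$ acts on the finite dimensional space $H^b(N_r;\CC)$. Finitely generated linear groups are residually finite, so $g$ acts trivially. Since $N'_r/N_r$ is cyclic, the restriction $H^b(N'_r;\CC)\to H^b(N_r;\CC)$ is then onto. Theorem~\ref{th:approx} gives $\beta_b(N')\geq\beta_b(N)$, a contradiction.
\end{proof}

Fix a residual chain $(Q_s)$ in $Q$ with indices $d_s$, and let $M_s\to M$ be the corresponding covers. Let $\hM=N\backslash\tM$. For a local system $V$ on $M$, let $\calH^i(V)$ be the space of $V$--valued $L^2$ harmonic $i$--forms on $\hM$, for metrics pulled back from $M$. The $L^2$ de Rham theorem~\cite{Dodziuk,Shubin} identifies this space with the reduced cohomology of a complex of matrices over $\CC[Q]$. By Theorem~\ref{th:approx}, its von Neumann dimension is
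\[
h^i(V)=\lim_{s\to\infty}\frac{\dim H^i(M_s;V)}{d_s}.
\]

For $j\leq n$, the space $W^j(V)=H^j(N;V)$ is a finite dimensional representation of $Q$. We will use the Lyndon--Hochschild--Serre spectral sequence
\begin{equation}\label{eq:ss}
H^i(Q_s;W^j(V))\ \Longrightarrow\ H^{i+j}(M_s;V).
\end{equation}
There is a constant $C_0$ such that, for all $i\leq n$, all $s$ and all coefficients,
\begin{equation}\label{eq:bound}
\dim H^i(Q_s;W)\leq C_0d_s\dim W\quad\text{and}\quad\dim H^i(M_s;V)\leq C_0d_s\rk V.
\end{equation}
The rows of~\eqref{eq:ss} below the $b$th are controlled by the number
\[
e(V)=\sum_{j<b}\dim W^j(V).
\]
As an $N$--module, $R_r$ is a sum of copies of $\CC[N/N_r]$. So Theorem~\ref{th:approx}, applied to $N$, shows that for a fixed $V$,
\begin{equation}\label{eq:small}
\lim_{r\to\infty}\frac{e(V\otimes R_r)}{\rk R_r}=0\quad\text{and}\quad\lim_{r\to\infty}\frac{\dim W^b(V\otimes R_r)}{\rk R_r}=\beta_b(N)\rk V.
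\end{equation}

\begin{lemma}\label{lem:a}
We have $\beta_i(Q)=0$ for $i<a$ and $\beta_a(Q)>0$. For every local system $V$ on $M$, we have $h^i(V)=0$ for $i<a$ and $h^a(V)=\beta_a(Q)\dim W^0(V)$.
\end{lemma}

\begin{proof}
Applying Theorem~\ref{th:approx} to the chain $\Gamma_r\cap\pi^{-1}(Q_{s(r)})$, with $s(r)$ growing fast enough, we see that $h^i(R_r)/\rk R_r\to\beta_i(\Gamma)$.

Suppose that the least $i$ with $\beta_i(Q)\neq0$ satisfies $i<a$, and consider position $(i,b)$ of~\eqref{eq:ss} for $V=R_r$. The incoming differentials start in columns less than $i$ and rows at most $n$, where the terms have dimension $o(d_s)$. The outgoing differentials end in rows less than $b$ and columns at most $n$. Hence
\[
h^{i+b}(R_r)\geq\beta_i(Q)\dim W^b(R_r)-C_0e(R_r).
\]
By~\eqref{eq:small} we get $\beta_{i+b}(\Gamma)\geq\beta_i(Q)\beta_b(N)>0$. As $i+b<n$, this contradicts Lemma~\ref{lem:singer}.

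If $\beta_a(Q)$ were also zero, then only the rows less than $b$ would contribute to $h^n(R_r)$. This would give $h^n(R_r)\leq C_0e(R_r)$ and so $\beta_n(\Gamma)=0$, again contradicting Lemma~\ref{lem:singer}. The statements about $h^i(V)$ follow since, in total degree at most $a$, every term of~\eqref{eq:ss} except the one in position $(a,0)$ has dimension $o(d_s)$.
\end{proof}

\section{Factoring the middle cohomology}\label{sec:products}

In this section we show that most of $\calH^n(V)$ is spanned by products. The result used later is Corollary~\ref{co:no zero}. We say that a local system \emph{comes from $Q$} if $N$ acts trivially on it.

\begin{proposition}\label{prop:products}
Let $V$ be a variation on $M$. There are a variation $E$ that comes from $Q$ and a class $\varepsilon\in\Ext^b(E,V)$ such that the closure of the image of the product map $\varepsilon\colon\calH^a(E)\to\calH^n(V)$ has von Neumann codimension at most $2C_0e(V)$.
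\end{proposition}

We do not know that~\eqref{eq:ss} degenerates or that $W^j(V)$ is semisimple. Formality serves as a substitute. Let $S^j$ be the semisimplification of $W^j(V)$, regarded as a local system on $M$. Let $U_s=\CC[Q/Q_s]$, so that $H^*(M_s;-)=\Ext^*(U_s,-)$.

\begin{lemma}\label{lem:formal}
There are classes $\varepsilon^j\in\Ext^j(S^j,V)$, for $0\leq j\leq b$, such that the subspace $\sum_j\varepsilon^j\cdot H^{n-j}(M_s;S^j)$ has codimension $o(d_s)$ in $H^n(M_s;V)$.
\end{lemma}

\begin{proof}
Let $T$ be the canonical truncation to degrees at most $b$ of the complex of $Q$--modules $\mathrm{RHom}_N(\CC,V)$. The cokernel of $H^n(Q_s;T)\to H^n(M_s;V)$ has dimension at most
\begin{equation}\label{eq:uses FPn}
\sum_{i<a}\dim H^i(Q_s;W^{n-i}(V)),
\end{equation}
which is $o(d_s)$ by Lemma~\ref{lem:a}. This map factors through $\Ext^n(U_s,\pi^*T)$, by way of the morphism $\pi^*T\to V$ given by adjunction. Here we use that $M$ is aspherical.

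The complex $\pi^*T$ is an iterated extension of the irreducible summands of the objects $S^j[-j]$. A quasi-equivalence of differential graded categories induces an equivalence of the triangulated categories of twisted complexes~\cite{BK}. So by Theorem~\ref{th:simpson}~(1), we may represent $\pi^*T$ by a twisted complex with underlying object $\bigoplus_{j\leq b}S^j[-j]$ over the category with morphisms $\Ext^*$ and zero differential. The morphism $\pi^*T\to V$ is then represented by a row of classes $\varepsilon^j\in\Ext^j(S^j,V)$. An element of $\Ext^n(U_s,\pi^*T)$ is represented by a column of classes $\alpha_j\in\Ext^{n-j}(U_s,S^j)$. Their composite is $\sum_j\pm\varepsilon^j\alpha_j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:products}]
By~\eqref{eq:bound}, the terms with $j<b$ in Lemma~\ref{lem:formal} span a space of dimension at most $C_0d_se(V)$. Write $S^b=E\oplus E'$, where $E$ is the sum of the irreducible summands that underlie variations. Write $\varepsilon^b=(\varepsilon,\varepsilon')$ accordingly. We bound the contribution of $\varepsilon'$.

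For an irreducible summand of $E'$, its images under $\tau=2,4,8,\dots$ are pairwise non-isomorphic by Theorem~\ref{th:simpson}~(2). So we can choose $\tau$ such that $\tau E'$ and $S^b$ have no common irreducible summand. As $\tau$ fixes each $U_s$, we have $h^a(\tau E')=h^a(E')=\beta_a(Q)\rk E'$. By Lemma~\ref{lem:a}, this implies that $\tau E'$ comes from $Q$. As $\tau$ also fixes $V$, the class $\tau\varepsilon'$ lies in $\Ext^b(\tau E',V)$. Its rank on $H^a(M_s;\tau E')$ equals the rank of $\varepsilon'$ on $H^a(M_s;E')$.

The restriction of $\tau\varepsilon'$ to $N$ is a $Q$--equivariant map $\tau E'\to W^b(V)$, which vanishes by the choice of $\tau$. Thus $\tau\varepsilon'$ has filtration at least $1$ in the spectral sequence of the extension. The classes of filtration $a$ in $H^a(M_s;\tau E')$ form a subspace of codimension $o(d_s)$. Their products with $\tau\varepsilon'$ have filtration at least $a+1$ in $H^n(M_s;V)$. That step of the filtration is built from the rows less than $b$, so it has dimension at most $C_0d_se(V)$.

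It follows that $\varepsilon\cdot H^a(M_s;E)$ has codimension at most $2C_0d_se(V)+o(d_s)$ in $H^n(M_s;V)$. Multiplication by $\varepsilon$ is induced by a chain map of finite free $\CC[Q]$--complexes, and its rank on cohomology is an integer combination of ranks of matrices. Theorem~\ref{th:approx}~(1) completes the proof.
\end{proof}

By~\eqref{eq:small} we can fix $r$ so large that the variation $V=V_0\otimes R_r$ satisfies
\begin{equation}\label{eq:choice}
2C_0e(V)<\rk R_r.
\end{equation}
Its top summand is $V^w=L\otimes R_r$. Take $E$ and $\varepsilon$ from Proposition~\ref{prop:products}. Split $E$ into irreducible summands, and split the harmonic representative of $\varepsilon$ on each summand into its components of pure level. For each component, take a separate copy of the summand and shift its grading so that the component has level zero. This can only enlarge the image of the product map. So we may assume that $E=\bigoplus E_j$, where each $E_j$ is irreducible, and that $\varepsilon$ is given by harmonic $\Hom(E_j,V)$--valued forms $\varepsilon_j$ of level zero.

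An $n$--form of level $n+w$ with values in $V$ has type $(n,0)$ and takes values in $V^w$. Hence the level $n+w$ part of $\calH^n(V)$ is the space $\calS$ of $L^2$ holomorphic sections of $K_M\otimes V^w$ on $\hM$. If $\gamma\in\calH^a(E_j)$ has level $n+w$, then the form $\varepsilon_j\wedge\gamma$ is $D''$--closed and so itself lies in $\calS$. We call such a $\gamma$ a \emph{factor} if $\varepsilon_j\wedge\gamma$ is not identically zero.

\begin{corollary}\label{co:no zero}
For every $p\in\hM$ there are an index $j$ and a factor $\gamma\in\calH^a(E_j)$ such that $\varepsilon_j\wedge\gamma$ does not vanish at $p$.
\end{corollary}

\begin{proof}
The product map preserves levels, so the closed span of the forms $\varepsilon_j\wedge\gamma$ has codimension at most $2C_0e(V)$ in $\calS$. Suppose all of these forms vanish at $p$. By $Q$--invariance, their span lies in the kernel of evaluation on the orbit $Qp$. Evaluation is a bounded equivariant map from $\calS$ to a Hilbert module of dimension $\rk R_r$, and it has dense image by $(*)$. Its kernel therefore has codimension $\rk R_r$, which contradicts~\eqref{eq:choice}.
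\end{proof}

\section{Constructing the foliation}\label{sec:foliation}

In this section we use the factors to prove the following.

\begin{theorem}\label{th:foliation}
There is a holomorphic Seifert fibration of $M$ with fibers of dimension $b$, such that the fundamental group of a general fiber has finite image in $Q$.
\end{theorem}

The flat bundle $E$ is trivial on $\hM$. Let $P$ be its period map on $\hM$ and let $m$ be the generic rank of $P$. Let $\hM^\circ$ be the set where $P$ has rank $m$; its complement is a proper analytic subset. On $\hM^\circ$, the components of the fibers of $P$ form a foliation $\calF$ with tangent bundle $\ker\omega_E$. We call a form \emph{horizontal} if its contraction with every real vector tangent to $\calF$ is zero.

\subsection{The rank of the period map}

We show that $m=a$. Both inequalities come from stretching the metric in the directions transverse to $\calF$. The first is a vanishing argument in the style of Girbau~\cite{Girbau}.

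\begin{lemma}\label{lem:lower}
We have $m\geq a$.
\end{lemma}

\begin{proof}
Suppose $m<a$. Take a factor $\gamma\in\calH^a(E_j)$ and set $\sigma=\varepsilon_j\wedge\gamma$. Let $G$ be the Hermitian holomorphic bundle $\Hom(E_j^{b+w},V^w)$ on $M$, and let $\eta$ be the component of $\varepsilon_j$ of type $(b,0)$ with values in $G$. Then $\sigma=\eta\wedge\gamma^{a,0}$. As $\theta^*$ has type $(0,1)$, the equations $D'\varepsilon_j=0$ and $D'\gamma=0$ give $\partial\eta=0$ and $\partial\gamma^{a,0}=0$.

We claim that $H^a(M,K_M\otimes G)=0$. For this claim only, give $L$ a smooth metric whose curvature $\omega_L$ is positive, and give $M$ the K\"ahler form $\omega_L+t\omega_E$. The eigenvalues of $\omega_L$ in this metric are positive and at least $n-m$ of them equal $1$. So any $a$ of them have sum at least $1$. The curvature of $E_j^{b+w}$ is a block of $-[\theta,\theta^*]$ and has norm $O(1/t)$, and $R_r$ is flat. For large $t$ the curvature term in the Bochner--Kodaira--Nakano identity is therefore positive on $G$--valued $(n,a)$--forms. This proves the claim.

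By Serre duality $H^b(M,G^*)=0$. Using the Hodge metric, we regard $\bar\eta$ as a $\dbar$--closed $(0,b)$--form with values in $G^*$. It is exact, so $\eta=\partial\kappa$ for a smooth form $\kappa$ on $M$. Then $\sigma=\partial(\kappa\wedge\gamma^{a,0})$. As $\sigma$ is holomorphic, $\{\sigma,\sigma\}=d\{\kappa\wedge\gamma^{a,0},\sigma\}$. Stokes' theorem for $L^1$--forms on a complete manifold gives $\sigma=0$, a contradiction.
\end{proof}

The next lemma is in the spirit of the vanishing theorems of Gromov~\cite{Gromov} and Jost--Zuo~\cite{JZ}.

\begin{lemma}\label{lem:upper}
We have $m=a$. For each factor $\gamma\in\calH^a(E_j)$ there is a closed horizontal $E_j$--valued form $\gamma_\infty$ on $\hM^\circ$, locally $L^2$ and of level $n+w$, such that $\varepsilon_j\wedge\gamma_\infty=\varepsilon_j\wedge\gamma$ and
\begin{equation}\label{eq:finite}
\int_{\hM^\circ}\abs{\gamma_\infty}_E^2\ \omega_E^a\wedge\omega^b<\infty.
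\end{equation}
Here $\omega$ is a K\"ahler form on $M$, and $\abs{\,\cdot\,}_E$ is defined by the transverse metric $\omega_E$ and the Hodge metric. If $E_j^k=0$ for all $k>b+w$, then $\gamma$ itself is horizontal.
\end{lemma}

\begin{proof}
Let $\varphi$ be the function on $\hM$ given by Lemma~\ref{lem:potential}. Set $\omega'=i\partial\dbar\varphi$ and $\omega_t=\omega+t\omega'$ for $t\geq0$. Each $\omega_t$ is a complete K\"ahler metric bi-Lipschitz to $\omega$. Let $\gamma_t$ be the $\omega_t$--harmonic projection of $\gamma$. It has level $n+w$.

The difference $\gamma-\gamma_t$ is a limit of forms $D''\alpha$, with $\alpha$ of degree $a-1$ and level $n+w$. For such $\alpha$ we have $\varepsilon_j\wedge\alpha=0$, since there is no nonzero $V$--valued form of degree $n-1$ and level $n+w$. As $D''\varepsilon_j=0$, we get
\begin{equation}\label{eq:same}
\varepsilon_j\wedge\gamma_t=\varepsilon_j\wedge\gamma\quad\text{for all }t.
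\end{equation}

By Lemma~\ref{lem:a} and bi-Lipschitz invariance, there are no nonzero $L^2$ harmonic forms of degree $a-2$ for $\omega_t$. Thus $\gamma_t$ is primitive for $\omega_t$. The forms $\gamma_t$ and $\gamma$ have the same reduced $L^2$--cohomology class, and $\omega_t^b-\omega^b$ is the differential of a bounded form. So $\int\{\gamma_t,\gamma_t\}\wedge\omega_t^b=\int\{\gamma,\gamma\}\wedge\omega^b$, and~\eqref{eq:HR} gives
\begin{equation}\label{eq:norm}
\norm{\gamma_t}_{\omega_t}=\norm{\gamma}_{\omega}.
\end{equation}

At a point of $\hM^\circ$, diagonalize $\omega'$ with respect to $\omega$. The eigenvalues $\lambda_1,\dots,\lambda_m$ are positive and the others, in the directions of $\calF$, are zero. In the integrand of $\norm{\,\cdot\,}_{\omega_t}^2$, the monomial $dz_I\wedge d\bar z_J$ has weight
\[
\frac{\prod_{k\leq m}(1+t\lambda_k)}{\prod_{k\in I}(1+t\lambda_k)\prod_{k\in J}(1+t\lambda_k)}.
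\]
On compact subsets of $\hM^\circ$ this is comparable to $t^{m-l}$ as $t\to\infty$, where $l\leq a$ is the number of horizontal covectors in the monomial. If $m>a$, then~\eqref{eq:norm} forces $\gamma_t\to0$ locally in $L^2$ on $\hM^\circ$, which contradicts~\eqref{eq:same}. With Lemma~\ref{lem:lower} we conclude that $m=a$.

Now the horizontal part of $\gamma_t$ is locally bounded in $L^2$ and the other parts tend to zero. Let $\gamma_\infty$ be a weak limit along a subsequence. It is closed and horizontal, and it satisfies~\eqref{eq:same}. For horizontal monomials the weights converge locally uniformly to those of the density $\abs{\,\cdot\,}^2_{\omega'}\,\omega'^a\wedge\omega^b$, up to a constant. Since $\omega_E\leq\omega'\leq C\omega_E$, weak lower semicontinuity and~\eqref{eq:norm} give~\eqref{eq:finite}.

Finally, if $E_j^k=0$ for $k>b+w$, then the forms $\alpha$ above all vanish. In that case $\gamma=\gamma_t=\gamma_\infty$ on $\hM^\circ$.
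\end{proof}

\subsection{The leaves}

We next show that the generic leaf closes up, and use this to verify the last hypothesis of Lemma~\ref{lem:upper}.

\begin{lemma}\label{lem:compact}
For almost every $p\in\hM^\circ$, the closure in $\hM$ of the leaf through $p$ is a compact irreducible analytic set of dimension $b$.
\end{lemma}

\begin{proof}
Take a factor $\gamma$ and set $g=\abs{\gamma_\infty}_E^2$. The holomorphic form $\varepsilon_j\wedge\gamma$ is nonzero almost everywhere, so $g>0$ almost everywhere. In a foliation chart and a flat frame, the closed horizontal form $\gamma_\infty$ is pulled back from a transversal. So are $\omega_E$ and the Hodge metric. Hence $g$ is essentially constant on almost every leaf.

Let $T$ be a small transversal on which $P$ is an embedding. The union of the leaves meeting $T$ is open, and $P$ defines a submersion from it to $T$ whose fibers are leaves. By~\eqref{eq:finite} and Fubini's theorem, almost all of these leaves have finite volume. The closure of a leaf is an irreducible component of a fiber of $P$ and has the same volume as the leaf. As $\hM$ covers a compact manifold, Lelong's inequality bounds from below the volume of this closure in any unit ball centered on it. So a closure of finite volume is compact.
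\end{proof}

\begin{lemma}\label{lem:top}
If $\calH^a(E_j)$ contains a factor, then $E_j^k=0$ for all $k>b+w$.
\end{lemma}

\begin{proof}
Let $\mathsf{E}$ be the space of flat sections of $E_j$ on $\hM$. For $p\in\hM$, let $F_p\subseteq\mathsf{E}$ be the step $F^{b+w+1}$ of the Hodge filtration at $p$. Let $Z$ be the compact closure of the leaf through a point $p$, with a resolution $Z'\to Z$. Consider the subspace
\[
\mathsf{K}_Z=\{u\in\mathsf{E}\mid\text{the closed $V$--valued form $\varepsilon_j(u)$ is exact on $Z'$}\}.
\]
It depends only on the compact smooth manifold $Z'$ and the homotopy class of $Z'\to\hM$. So only countably many subspaces arise in this way.

The Hodge decomposition of $\mathsf{E}$ is constant along $Z$. If $u$ lies in its $k$th summand, then $\varepsilon_j(u)$ has level $k$ on $Z'$. For $k>b+w$ this form vanishes, so $F_p\subseteq\mathsf{K}_Z$. For $k=b+w$ it has type $(b,0)$ and values in $V^w$. If it is nonzero, then $\int_{Z'}\{\varepsilon_j(u),\varepsilon_j(u)\}\neq0$ and it is not exact. For almost every $p$ such a nonzero form exists, because $\gamma_\infty$ is horizontal and $\varepsilon_j^{b,0}\wedge\gamma_\infty^{a,0}\neq0$ at $p$. Hence $\mathsf{K}_Z\neq\mathsf{E}$.

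For a subspace $\mathsf{K}$, the set $\{p\mid F_p\subseteq\mathsf{K}\}$ is analytic. Countably many of these sets, with $\mathsf{K}\neq\mathsf{E}$, cover almost all of $\hM$, so one of them is all of $\hM$. The span of the $F_p$ is therefore a proper $Q$--invariant subspace of $\mathsf{E}$. As $E_j$ is irreducible, it is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:foliation}]
By Lemmas~\ref{lem:upper} and~\ref{lem:top}, every factor is a closed form of type $(a,0)$ on $\hM$ that is horizontal on $\hM^\circ$. Its components in a flat frame are closed holomorphic $a$--forms. By Corollary~\ref{co:no zero}, for each $p\in\hM$ one such component does not vanish at $p$. It is decomposable on $\hM^\circ$ and hence everywhere. Near $p$ its kernel is an integrable holomorphic subbundle of rank $b$ that extends the tangent bundle of $\calF$.

These local extensions agree because $\hM^\circ$ is dense. So $\calF$ extends to a nonsingular $Q$--invariant foliation of $\hM$, which descends to $M$. The compact sets of Lemma~\ref{lem:compact} are leaves of the extension. They have trivial holonomy, since $P$ is constant on leaves and injective on a transversal. Their images in $M$ are compact leaves with finite holonomy whose fundamental groups have finite image in $Q$.

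Pereira proved that if a nonsingular holomorphic foliation of a compact K\"ahler manifold has one compact leaf with finite holonomy, then all leaves are compact with finite holonomy~\cite{Pereira}. This gives the Seifert fibration.
\end{proof}

\section{Seifert fibrations of ball quotients}\label{sec:ball}

The purpose of this section is to exclude the fibration of Theorem~\ref{th:foliation} when $M$ is a ball quotient. The strategy of playing a Chern class identity against the Schwarz lemma is that of Koziarz--Mok~\cite{KM}, who treat bases of constant holomorphic sectional curvature. For a general base we use a K\"ahler--Einstein metric and the Schwarz lemma for volumes. The end of the proof is a case of a theorem of Umehara~\cite{Umehara}, by the method of Calabi~\cite{Calabi}.

\begin{proposition}\label{prop:ball}
A compact manifold $M=\Gamma\backslash\BB^n$ has no holomorphic Seifert fibration $f\colon M\to Y$ with $0<\dim Y<n$.
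\end{proposition}

\begin{proof}
Suppose there is one, and set $a=\dim Y$ and $b=n-a$. Let $\omega=-i\partial\dbar\log(1-\abs{z}^2)$ and $x=[\omega]/2\pi$. Then $\Ric\omega=-(n+1)\omega$ and $c(M)=(1-x)^{n+1}$ in real cohomology. Set $y=c_1(K_Y)/(a+1)$, where $K_Y$ is the orbifold canonical bundle.

The tangent bundle along the fibers has rank $b$, so the component of $c(M)\,f^*c(Y)^{-1}$ in $H^{2b+2}(M)$ vanishes. Integrate this relation along the fibers. Terms with fewer than $b$ factors of $x$ contribute zero, and $\binom{n+1}{b+1}=\frac{a+1}{b+1}\binom{n+1}{b}$. We obtain
\begin{equation}\label{eq:chern}
f_*(x^{b+1})=(b+1)\,f_*(x^b)\,y.
\end{equation}
The number $f_*(x^b)$ is positive and $f_*(\omega^{b+1})$ is an orbifold K\"ahler form. So $y$ is a K\"ahler class. By the Aubin--Yau theorem, which holds for orbifolds~\cite{Faulk}, there is a K\"ahler form $\omega_Y$ with $\Ric\omega_Y=-(a+1)\omega_Y$. Its class is $2\pi y$. Setting $\chi=f^*\omega_Y$ and multiplying~\eqref{eq:chern} by $y^{a-1}$, we find
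\[
\int_M\omega^{b+1}\wedge\chi^{a-1}=(b+1)\int_M\omega^b\wedge\chi^a.
\]
Let $s_k$ be the $k$th elementary symmetric function of the $a$ positive eigenvalues of $\chi$ with respect to $\omega$. Then $\binom nk\omega^{n-k}\wedge\chi^k=s_k\,\omega^n$, so the last equation reads
\begin{equation}\label{eq:integral}
\int_M(s_{a-1}-a\,s_a)\,\omega^n=0.
\end{equation}

Given a point of $\BB^n$, consider the totally geodesic copy of $\BB^a$ through it that is orthogonal to the fiber there. On this copy, $\omega$ is Einstein with constant $-(a+1)$, and so is $\chi$ wherever it is nondegenerate. The Ahlfors--Schwarz lemma for volume forms gives $\chi^a\leq\omega^a$ on $\BB^a$. Thus $0<s_a\leq1$ on $M$. By the inequality of arithmetic and geometric means,
\[
s_{a-1}\geq a\,s_a^{(a-1)/a}\geq a\,s_a.
\]
Now~\eqref{eq:integral} forces $s_a=1$ everywhere, that is, $\omega^n=\binom na\omega^b\wedge\chi^a$.

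Parametrize a small piece of a fiber by a holomorphic embedding $u\mapsto z(u)\in\BB^n$. In a foliation chart, the coefficient of $\chi^a$ is constant along the fiber. So the volume density of the induced metric on this piece is
\[
\abs{\phi(u)}^2\,(1-\abs{z}^2)^{-(n+1)}
\]
for a nowhere zero holomorphic function $\phi$. The same density equals $\pm G\,(1-\abs{z}^2)^{-(b+1)}$, where $G$ is the Gram determinant of the vector $(1,z(u))$ and its $b$ partial derivatives for the Hermitian form of signature $(1,n)$. By the Cauchy--Binet formula, $G$ is a finite signed sum of squared moduli of holomorphic functions. Comparing the two expressions and polarizing, we get finitely many holomorphic functions $g_k$ with
\[
\bigl(1-\langle z(u),z(u')\rangle\bigr)^{-a}=\sum_k\pm g_k(u)\overline{g_k(u')}.
\]
The right side is a kernel of finite rank. The left side is $\sum_Ic_I\,z(u)^I\overline{z(u')^I}$ with every $c_I>0$. As polynomials interpolate arbitrary values on a finite set, it defines a positive definite matrix on every finite set of distinct points. The fiber has positive dimension, so this is a contradiction.
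\end{proof}

\section{Proofs of Theorems~\ref{th:lattice} and~\ref{th:fibration}}\label{sec:proofs}

It remains to compare $N$ with the fiber group and to assemble the results above.

\begin{proof}[Proof of Theorem~\ref{th:fibration}]
Let $f\colon M\to Y$ be the fibration from Theorem~\ref{th:foliation}. It has $\dim Y=a$, and $0<a<n$. Let $Z$ be a general fiber and let $\Delta$ be the image of $\pi_1(Z)$ in $\Gamma$. This is a normal subgroup. Its image in $Q$ is finite, so $\Delta\cap N$ has finite index in $\Delta$.

Up to homotopy, $M$ is a fiber bundle with fiber $Z$ over the classifying space $BY$ of the orbifold. So the contractible space $\tM$ fibers over the universal cover of $BY$, and the fiber is the cover $\widehat Z\to Z$ with deck group $\Delta$. Base and fiber have rational homology in only finitely many degrees. In the Serre spectral sequence, the tensor product of their top nonzero homology groups survives. Hence $\widehat Z$ is rationally acyclic. It follows that $\Delta$ is of type $\FP_\infty$ and that $\widehat Z$ computes its $L^2$--Betti numbers.

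Restrict the K\"ahler form of Lemma~\ref{lem:singer} to $\widehat Z$. Gromov's theorem gives $\beta_j(\Delta)=0$ for $j\neq b$. Thus $\beta_j(\Delta\cap N)=0$ for $j<b$, and $\beta_b(\Delta\cap N)$ is finite. Since $\beta_b(N)\neq0$, Theorem~\ref{th:ST} shows that $\Delta\cap N$ has finite index in $N$. So $N$ is commensurable with $\Delta$ and is of type $\FP_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lattice}]
Suppose that $N$ is a nontrivial normal subgroup of infinite index and of type $\FP_n$. It is infinite, since $\Gamma$ is Zariski dense in the center-free simple group $\PU(n,1)$. Intersecting with a torsion-free subgroup of finite index, we may assume that $M=\Gamma\backslash\BB^n$ is a manifold. It is aspherical and projective, and $\Gamma$ is residually finite. The adjoint representation defines a variation on $M$ whose period map is an immersion, so its Griffiths line bundle is ample. Theorem~\ref{th:fibration} now gives a fibration that is excluded by Proposition~\ref{prop:ball}.
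\end{proof}

\section{Remarks on the hypotheses}\label{sec:remarks}

We end by indicating where the exponent $n$ enters and which manifolds the results cover.

\subsection{The role of type \texorpdfstring{$\FP_n$}{FPn}}

The hypothesis is used in degree $n$ to show that $b<n$, and to discard the term $H^0(Q_s;H^n(N;V))$ in Lemma~\ref{lem:a} and in~\eqref{eq:uses FPn}. If $H^n(N;V)$ is infinite dimensional, this term can carry a definite fraction of the middle cohomology. Then the holomorphic products may have common zeros. This agrees with Kapovich's theorem that a singular fibration of a complex hyperbolic surface over a hyperbolic curve gives a kernel that is not finitely presented~\cite{Kapovich}.

\subsection{Other manifolds}

Theorem~\ref{th:fibration} applies to every aspherical projective manifold with residually finite fundamental group that has a finite holomorphic map to a compact smooth quotient of a bounded symmetric domain. Indeed, one pulls back the adjoint variation. Examples are products of hyperbolic curves and the Atiyah--Kodaira surfaces, where the fibrations in the conclusion do occur. The proof uses compactness and the complex structure throughout. It says nothing about non-uniform lattices or about real hyperbolic lattices.

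\end{document}
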